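\documentclass[twoside,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{MainTheorem}{Theorem}

\newcommand{\bi}{\boldsymbol{i}}
\newcommand{\bj}{\boldsymbol{j}}
\newcommand{\ub}{{\underline{\beta}}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Si}{\mathfrak{S}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Des}{\operatorname{Des}}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\height}{\operatorname{ht}}
\newcommand{\lmod}[1]{#1\text{-}\mathrm{mod}}
\newcommand{\al}{\alpha}
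\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\La}{\Lambda}

\begin{document}

\title{Wall-crossing for semicuspidal KLR algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the derived category of a semicuspidal KLR algebra does not depend on the convex order, in every symmetrizable Kac--Moody type and over every field. The equivalences are explicit complexes of induction and restriction functors, and they define an action of the fundamental groupoid of a hyperplane complement. For an indivisible root they are composites of perverse equivalences, and the semicuspidal algebra is a symmetric order. For cyclotomic KLR algebras we obtain derived equivalences across all walls, including those which the Weyl group does not cross.
\end{abstract}

\maketitle

\section{Introduction}

A convex order on the positive roots cuts the representation theory of the Khovanov--Lauda--Rouquier (KLR) algebras $R_\theta$ \cite{KL1,KL2,Ro} into pieces, which are governed by the {\em semicuspidal algebras}. This was worked out for finite types in \cite{Kato,BKM} and for affine types in \cite{Kl,TW,McN,KM}. Kleshchev and Muth \cite{KM} showed that KLR algebras of affine $ADE$ types are properly stratified when the characteristic is large enough. The restriction was removed by Murata \cite{Mu}, who also treats orders coming from reduced expressions in arbitrary type; see also \cite{MM2}.

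A stratification is useful to the extent that one understands its strata. In affine $ADE$ types the semicuspidal algebra of the null root $\de$ is Morita equivalent to a polynomial ring over a zigzag algebra \cite{KMz}. The algebras for $n\de$ are studied in \cite{KMz,MM,Mu2}, and they enter the proof of Turner's conjecture on blocks of symmetric groups \cite{EK}. For imaginary roots of indefinite type, Tingley and Webster \cite{TW} counted the irreducible semicuspidal modules, but we know of no general description of the algebras. Even their Morita class depends on the order, see \S\ref{SSExample}.

This paper has two aims. The first is to prove that the {\em derived} category of a semicuspidal algebra is independent of the order. The second is to show that the self-duality of the zigzag algebra is shared by the semicuspidal algebra of every indivisible root. We work in arbitrary symmetrizable type, over an arbitrary field $k$, and with arbitrary parameters.

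Here is an outline. Section~\ref{SKLR} contains preliminaries on KLR algebras. In Section~\ref{SSemi} we replace convex orders by linear functionals. Fix $\theta\neq 0$ in the positive root cone $Q_+$. A {\em cut} is an element $\be\neq 0,\theta$ with $\be,\theta-\be\in Q_+$. A {\em stability condition} is a real linear functional $\ka$ on the root lattice with $\ka(\theta)=0$. Its semicuspidal algebra is
$$C^\ka=C^\ka_\theta:=R_\theta/\langle 1_{\be,\theta-\be}\mid \be \text{ a cut with } \ka(\be)>0\rangle .$$
We call $\ka$ {\em generic} if it vanishes on no cut other than the rational multiples of $\theta$. The generic stability conditions form the chambers of a finite hyperplane arrangement. The algebras $C_{m\al}$ of \cite{McN,KM} are of the form $C^\ka_{m\al}$ with $\ka$ generic.

In Section~\ref{SRes} we resolve $C^\ka$ by bimodules which are projective on each side. Write $R=R_\theta$ and put
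$$K^\ka_j:=\bigoplus_{\ub} R1_\ub\otimes_{R_\ub}1_\ub R,$$
where $\ub=(\be_0,\dots,\be_j)$ runs over the compositions of $\theta$ such that $\ka(\be_0+\dots+\be_r)>0$ for all $r<j$.

\begin{MainTheorem}\label{T1}
For every stability condition $\ka$, the alternating sums of the natural maps give an exact sequence of bimodules
$$\dots\to K^\ka_2\to K_1^\ka\to K^\ka_0=R\to C^\ka\to 0 .$$
\end{MainTheorem}

Section~\ref{SWall} contains our main result. Define the {\em wall-crossing functor}
$$\Phi_{\ka',\ka}:=C^{\ka'}\otimes^{L}_R-\,:\ D^b(\lmod{C^\ka})\to D^b(\lmod{C^{\ka'}}).$$
By Theorem~\ref{T1}, it is computed by a complex of functors $\Ind_\ub\Res_\ub$.

\begin{MainTheorem}\label{T2}
Let $\ka,\ka',\ka''$ be generic. Then $\Phi_{\ka',\ka}$ is an equivalence. If no hyperplane separates $\ka'$ from both $\ka$ and $\ka''$, then $\Phi_{\ka'',\ka'}\circ\Phi_{\ka',\ka}\cong\Phi_{\ka'',\ka}$. Consequently these functors define, up to isomorphism of functors, an action of the fundamental groupoid of the complexified complement of the arrangement.
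\end{MainTheorem}

We call $\theta$ {\em indivisible} if its coefficients have no common factor. The {\em $\ka_0$-level} of a word is the number of its non-empty prefixes on which $\ka_0$ vanishes.

\begin{MainTheorem}\label{T3}
Let $\theta$ be indivisible and let $\ka_0,\eta$ be stability conditions. Assume that $\ka_\pm:=\ka_0\pm\varepsilon\eta$ are generic for small $\varepsilon>0$. Let $\F_d^\pm$ be the category of $C^{\ka_\pm}$-modules all of whose words have $\ka_0$-level at most $d$. Then $\Phi_{\ka_-,\ka_+}$ is a perverse equivalence with respect to these filtrations, with shift $d-1$ on $\F^+_d/\F^+_{d-1}$.
\end{MainTheorem}

Any two adjacent chambers are of this form. In Section~\ref{SSym} we compute the canonical module of $C^\ka$ over the center $Z$ of $R$. A finite dimensional graded algebra $A$ is {\em symmetric of degree $m$} if $A^*\cong q^{-m}A$ as graded bimodules.

\begin{MainTheorem}\label{T4}
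Let $\theta$ be an indivisible root, $\ka$ be generic, and $C:=C^\ka$. Then $C$ is a Cohen--Macaulay $Z$-module of dimension one, and its canonical module is isomorphic to $q^{(\theta,\theta)}C$ as a bimodule. If the type is symmetric and the polynomials $Q_{ij}(u,v)$ depend only on $u-v$, then $C\cong C'\otimes k[z]$, where $C'$ is finite dimensional and symmetric of degree $2-(\theta,\theta)$.
\end{MainTheorem}

By \cite{TW}, the number of irreducible $C$-modules is the root multiplicity $\dim\mathfrak g_\theta$. So in every Kac--Moody algebra, each indivisible root space is categorified by a derived equivalence class of symmetric orders.

Cyclotomic KLR algebras $R^\La_\theta$ arise from the special case where one coefficient of the root equals $1$. The other chambers then give Webster's steadied quotients \cite{We1}. We deduce in \S\ref{SSCyc} that all of these are symmetric and derived equivalent to $R^\La_\theta$. For $R_\theta^\La$ itself, symmetry is known \cite{SVV}. Crossing a wall inside the Tits cone is the situation of the Chuang--Rouquier equivalences \cite{CR}; cf.\ \cite{MW}. Theorem~\ref{T2} also crosses the boundary of the Tits cone, such as the wall $\ka(\de)=0$ for blocks of symmetric groups, and all walls beyond it. It even relates cyclotomic algebras of different Lie types, see \S\ref{SSExample}. The proofs use no categorical actions. Section~\ref{SRed} records a consequence of Theorem~\ref{T1} for reduction modulo $p$.

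The closest earlier results concern quiver varieties in characteristic zero. Derived wall-crossing equivalences for their quantizations, their perversity, and the role of the functor between opposite chambers are found in \cite{BPW,BL,Lo}. They are linked to steadied quotients in \cite{We2}, and a version for coherent sheaves is in \cite{HLS}. These works suggested the form of Theorems~\ref{T2} and~\ref{T3}. The complex $K^\ka$ is modelled on the solution of the Harder--Narasimhan recursion in \cite{LR,Re}, and on the duality complexes of \cite{DL,SK,Au,CaR}. Resolutions of standard modules in finite types were constructed in \cite{BKM,BKS}. We do not obtain presentations of the algebras $C^\ka$, and we do not compare our functors with the Rickard complexes of \cite{CR}.

\section{KLR algebras}\label{SKLR}

\subsection{Presentation}
Fix a symmetrizable Cartan datum with finite index set $I$, simple roots $\al_i$, and root lattice $Q$. Put $d_i:=(\al_i,\al_i)/2\in\Z_{>0}$. Choose polynomials $Q_{ij}(u,v)=Q_{ji}(v,u)$ over $k$ with $Q_{ii}=0$. For $i\neq j$ we require $Q_{ij}$ to be homogeneous of degree $-2(\al_i,\al_j)$, where $\deg u=2d_i$ and $\deg v=2d_j$, and we require $Q_{ij}(u,0)\neq 0$.

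Let $n:=\height(\theta)$, and let $I^\theta$ be the set of words $\bi=(i_1,\dots,i_n)$ with $\sum_r\al_{i_r}=\theta$. The algebra $R=R_\theta$ is generated by orthogonal idempotents $1_{\bi}$ with sum $1$, by elements $y_1,\dots,y_n$ commuting with each other and with the $1_{\bi}$, and by $\psi_1,\dots,\psi_{n-1}$. The remaining relations are $\psi_r1_{\bi}=1_{s_r\bi}\psi_r$, $\psi_r\psi_t=\psi_t\psi_r$ for $|r-t|>1$, and
\begin{gather*}
(y_t\psi_r-\psi_ry_{s_r(t)})1_{\bi}=\de_{i_r,i_{r+1}}(\de_{t,r+1}-\de_{t,r})1_{\bi},\qquad
\psi_r^21_{\bi}=Q_{i_r,i_{r+1}}(y_r,y_{r+1})1_{\bi},\\
(\psi_{r+1}\psi_r\psi_{r+1}-\psi_r\psi_{r+1}\psi_r)1_{\bi}=\de_{i_r,i_{r+2}}\frac{Q_{i_r,i_{r+1}}(y_{r+2},y_{r+1})-Q_{i_r,i_{r+1}}(y_r,y_{r+1})}{y_{r+2}-y_r}1_{\bi}.
\end{gather*}
It is graded by $\deg y_r1_{\bi}=2d_{i_r}$ and $\deg\psi_r1_{\bi}=-(\al_{i_r},\al_{i_{r+1}})$. We write $\lmod R$ for the category of finitely generated graded modules, and $q$ for the upward degree shift. The {\em words} of a module $M$ are the $\bi$ with $1_{\bi}M\neq0$.

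We use the following facts from \cite{KL1,KL2,Ro}. Let $P:=\bigoplus_{\bi}k[y_1,\dots,y_n]1_{\bi}$. The center $Z=P^{\Si_n}$ of $R$ is a polynomial ring in $n$ variables, and $P$ is free of finite rank over it. Fix a reduced expression for each $w\in\Si_n$, and use it to define $\psi_w$. The $\psi_w$ form a basis of $R$ as a left and as a right $P$-module. Put $R^{<\ell}:=\sum_{\ell(w)<\ell}\psi_wP$. For $f\in P$ we have
\begin{equation}\label{ETri}
\begin{aligned}
f\psi_w&\equiv\psi_w\,w^{-1}(f)&&\pmod{R^{<\ell(w)}},\\
\psi_u\psi_v&\equiv\de_{\ell(uv),\,\ell(u)+\ell(v)}\,\psi_{uv}&&\pmod{R^{<\ell(u)+\ell(v)}}.
\end{aligned}
\end{equation}
Let $w_0$ be the longest element of $\Si_n$. There is an involutive automorphism $\sigma$ of $R$ which acts on $P$ as $w_0$ and sends $\psi_r1_{\bi}$ to $(-1)^{\de_{i_r,i_{r+1}}}\psi_{n-r}1_{w_0\bi}$. We denote by ${}_\sigma R$ the bimodule $R$ with left action twisted by $\sigma$.

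\subsection{Induction and restriction}
A {\em composition} of $\theta$ is a tuple $\ub=(\be_0,\dots,\be_j)$ of non-zero elements of $Q_+$ with sum $\theta$. Its {\em cuts} are the sums $\be_0+\dots+\be_r$ with $r<j$. We have the subalgebra $R_\ub=R_{\be_0}\otimes\dots\otimes R_{\be_j}$ with identity $1_\ub$, and the functors
$$\Ind_\ub=R1_\ub\otimes_{R_\ub}-,\qquad \Res_\ub=1_\ub\cdot-,\qquad \Coind_\ub=\Hom_{R_\ub}(1_\ub R,-).$$
Put $\Des(w):=\{s\mid w(s)>w(s+1)\}$. The right $R_\ub$-module $R1_\ub$ is free on the elements $\psi_w1_\ub$ such that $\Des(w)$ is contained in the set of heights of the cuts of $\ub$. Likewise $1_\ub R$ is a free left $R_\ub$-module. So all three functors are exact.

\subsection{The canonical bimodule}

\begin{Lemma}\label{LRev}
Let $X$ be a graded $R$-bimodule which is free as a right module on one element $\xi$ of degree $m$. If $f\xi=\xi\,w_0(f)$ for all $f\in P$, then $X\cong q^m\,{}_\sigma R$.
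\end{Lemma}
\begin{proof}
We have $x\xi=\xi\,\sigma(g(x))$ for a degree preserving algebra endomorphism $g$ of $R$ which fixes $P$ pointwise. It suffices to show that $g$ is conjugation by a unit of degree zero.

The element $x:=g(\psi_r)-\psi_r$ satisfies $fx=x\,s_r(f)$ for all $f\in P$. Comparing the longest terms by (\ref{ETri}), we get $x=\psi_rf_1+f_0$ with $f_0,f_1\in P$. If $i_r\neq i_{r+1}$, then $f_01_{\bi}=0$, and $f_11_{\bi}$ is a scalar by degrees. If $i_r=i_{r+1}$, the same holds by degrees, and $y_{r+1}x=xy_r$ forces this scalar to vanish. Thus $g(\psi_r1_{\bi})=c(s_r,\bi)\psi_r1_{\bi}$ for scalars $c(s_r,\bi)$, which equal $1$ when $i_r=i_{r+1}$.

The quadratic relations and the leading terms of the braid relations show that $c$ extends to a function $\Si_n\times I^\theta\to k^\times$ with $c(uv,\bi)=c(u,v\bi)c(v,\bi)$. Choose a word $\bj$ whose stabilizer is generated by simple transpositions. Then $c(-,\bj)$ is trivial on this stabilizer, so $e(w\bj):=c(w,\bj)$ is well defined. The map $g$ is conjugation by $\sum_{\bi}e(\bi)1_{\bi}$.
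\end{proof}

Let $\omega_Z$ be the graded canonical module of $Z$. It is free of rank one, generated in the sum of the degrees of the variables. Put $\omega_R:=\Hom_Z(R,\omega_Z)$. The integers
$$D:=\sum_{r=1}^n2d_{i_r},\qquad m_0:=\deg\psi_{w_0}1_{\bi}=\frac{D-(\theta,\theta)}2$$
do not depend on $\bi\in I^\theta$.

\begin{Lemma}\label{LOmega}
We have $\omega_R\cong q^{D-m_0}\,{}_\sigma R$ as bimodules.
\end{Lemma}
\begin{proof}
Define $t:R\to P$ by $t(\sum_w\psi_wf_w)=f_{w_0}$. By (\ref{ETri}), we have $t(fx)=w_0(f)t(x)$ for $f\in P$, and the matrix $(t(\psi_{w_0u^{-1}}\psi_v))_{u,v}$ is unitriangular. Hence $x\mapsto t(x\,\cdot)$ is an isomorphism from $R$ to the dual of the right $P$-module $R$. Let $\lambda$ generate $\Hom_Z(P,\omega_Z)\cong q^DP$. Then $\xi:=\lambda\circ t$ has degree $D-m_0$ and freely generates $\omega_R$ as a right module. Moreover $\xi(xf)=\xi(w_0(f)x)$. So Lemma~\ref{LRev} applies.
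\end{proof}

For finite dimensional modules the next statement is contained in \cite[Theorem 2.2]{LV}.

\begin{Corollary}\label{CCoind}
If $\theta=\be+\ga$, then $\Coind_{\be,\ga}$ is isomorphic to the composite of $\Ind_{\ga,\be}$ with a $Z$-linear equivalence $\lmod{R_{\be,\ga}}\to\lmod{R_{\ga,\be}}$.
\end{Corollary}
\begin{proof}
Put $\omega':=\Hom_Z(R_{\be,\ga},\omega_Z)\cong\omega_{R_\be}\otimes\omega_{R_\ga}$. This is an invertible bimodule by Lemma~\ref{LOmega}. By adjunction, $\Coind_{\be,\ga}\omega'\cong\omega_R1_{\be,\ga}$. By Lemma~\ref{LOmega} again, the latter is a shift of $R1_{\ga,\be}$, with right action given by $\sigma:R_{\be,\ga}\to R_{\ga,\be}$. Finally, $\Coind_{\be,\ga}$ is the tensor product with a bimodule, since $1_{\be,\ga}R$ is free of finite rank.
\end{proof}

\section{Semicuspidal modules}\label{SSemi}

\subsection{Stability conditions}
Let $\ka$ be a stability condition. We write $\bi_{\leq s}:=(i_1,\dots,i_s)$ and $\ka(\bi_{\leq s}):=\ka(\al_{i_1}+\dots+\al_{i_s})$. The word $\bi$ is {\em semistable} if $\ka(\bi_{\leq s})\leq0$ for all $s$. So $C^\ka$-modules are the $R$-modules all of whose words are semistable. The {\em level} of $\bi$ is
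$$\lev(\bi):=|\{1\leq s\leq n\mid\ka(\bi_{\leq s})=0\}|.$$
A semistable word is uniquely a concatenation of $\lev(\bi)$ {\em pieces}, such that $\ka$ is zero on each piece and negative on its proper non-empty prefixes.

We recall the link with convex orders. Let $\preceq$ be a convex preorder in which only proportional roots are equivalent, let $\al$ be a root, and let $\theta=m\al$. By \cite[\S1]{TW} there is a stability condition $\ka$ which, among the roots of height at most $n$, is positive on those $\succ\al$ and negative on those $\prec\al$. These conditions are open, so $\ka$ can be chosen generic. Semicuspidal modules are clearly $C^\ka$-modules, and the converse follows from the cuspidal decomposition \cite[\S2]{TW}. Thus $C^\ka_\theta$ is the semicuspidal algebra $C_{m\al}$ of \cite{McN,KM}.

\subsection{Supports}
A geometric point of $\operatorname{Spec}Z$ is a multiset of pairs $(i_1,a_1),\dots,(i_n,a_n)$ with $\bi\in I^\theta$ and $a_r\in\bar k$. Its {\em graph} has vertices $1,\dots,n$, with $r$ and $s$ joined when $i_r\neq i_s$ and $Q_{i_r,i_s}(a_r,a_s)=0$.

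\begin{Lemma}\label{LSupp}
Let $M$ be a finitely generated, not necessarily graded, $C^\ka$-module whose words have level at most $d$. Then the graph of any geometric point in the support of $M$ has at most $d$ connected components. In particular, this support has dimension at most $d$.
\end{Lemma}
\begin{proof}
We may assume that $k=\bar k$. Let $\mathfrak m$ be a maximal ideal of $Z$ with $M/\mathfrak mM\neq0$. This quotient contains a joint eigenvector $v$ for $P$, say of word $\bi$ and with eigenvalues $a_1,\dots,a_n$.

Put $\varphi_r:=\psi_r$ if $i_r\neq i_{r+1}$, and $\varphi_r:=\psi_r(y_r-y_{r+1})+1$ otherwise. Then $\varphi_r^2v$ equals $Q_{i_r,i_{r+1}}(a_r,a_{r+1})v$ or $v$, respectively. So if $r$ and $r+1$ are not joined, $\varphi_rv$ is a non-zero joint eigenvector for which the pairs in positions $r$ and $r+1$ are interchanged. Hence we obtain a word of $M$ by listing the connected components one after another, in any order.

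Putting a given component first shows that $\ka$ is non-positive on it. Since $\ka(\theta)=0$, it follows that $\ka$ vanishes on every component. So the number of components is at most the level of such a word, which is at most $d$.

For $i\neq j$, the polynomial $Q_{ij}$ is monic in each variable up to a scalar. So one coordinate $a_r$ determines the other coordinates in its component up to finitely many choices. This gives the bound on the dimension.
\end{proof}

\section{Resolving semicuspidal algebras}\label{SRes}

\subsection{Complexes attached to sets of cuts}
For a composition $\ub=(\be_0,\dots,\be_j)$ put $K(\ub):=R1_\ub\otimes_{R_\ub}1_\ub R$. This bimodule is finitely generated and projective on each side, and $Z$ acts centrally on it. We have
$$K(\ub)\otimes_RM=\Ind_\ub\Res_\ub M,\qquad\Hom_R(K(\ub),M)=\Coind_\ub\Res_\ub M.$$
For $0\leq r<j$, let $\partial_r:K(\ub)\to K(\be_0,\dots,\be_r+\be_{r+1},\dots,\be_j)$ be the map $x\otimes x'\mapsto x\otimes x'$.

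Let $\Sigma$ be any set of cuts. Let $K^\Sigma_j$ be the sum of the $K(\be_0,\dots,\be_j)$ over all compositions whose cuts lie in $\Sigma$. With the differential $\sum_r(-1)^r\partial_r$, this is a complex $K^\Sigma$ in homological degrees $0,\dots,n-1$. For a word $\bj$, let $\Sigma(\bj)$ be the set of all $s$ such that the weight of $\bj_{\leq s}$ lies in $\Sigma$. We say that $w\in\Si_n$ is {\em critical} for $\bi$ if
$$\Des(w)=\Sigma(w^{-1}\bi),\qquad\text{where } w^{-1}\bi=(i_{w(1)},\dots,i_{w(n)}).$$

\begin{Lemma}\label{LFilt}
Let $M$ be any $R$-module and $\bi\in I^\theta$. The complex $1_{\bi}K^\Sigma\otimes_RM$ has a finite filtration, natural in $M$, whose associated graded complex is a direct sum of complexes $X_w$ for $w\in\Si_n$. If $w$ is critical for $\bi$, then $X_w$ is $\psi_w\otimes1_{w^{-1}\bi}M$ placed in homological degree $|\Des(w)|$. Otherwise $X_w$ is acyclic.
\end{Lemma}
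\begin{proof}
Compositions $\ub$ with $1_\ub1_{\bj}\neq0$ correspond to subsets $S\subseteq\{1,\dots,n-1\}$, by taking the heights of the cuts. These cuts lie in $\Sigma$ exactly when $S\subseteq\Sigma(\bj)$. So the complex is a direct sum of spaces $\psi_w\otimes1_{w^{-1}\bi}M$, one for each pair $(w,S)$ with
$$\Des(w)\subseteq S\subseteq\Sigma(w^{-1}\bi),$$
placed in degree $|S|$. Filter it by $\ell(w)$.

Consider the component of the differential which removes $s\in S$. If $s\notin\Des(w)$, it maps the summand $(w,S)$ identically, up to sign, onto the summand $(w,S\setminus\{s\})$. If $s\in\Des(w)$, write $w=w'w''$, where $w''\neq1$ lies in the larger parabolic subgroup and $w'$ is a minimal coset representative. By (\ref{ETri}), the image then lies in the span of the summands with shorter permutations.

So $X_w$ is the tensor product of $1_{w^{-1}\bi}M$ with the chain complex of the Boolean interval from $\Des(w)$ to $\Sigma(w^{-1}\bi)$. This is acyclic unless the interval consists of a single point.
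\end{proof}

The complex $K^\ka$ of the introduction is $K^\Sigma$ for $\Sigma=\{\be\mid\ka(\be)>0\}$. The next statement is a form of Langlands' combinatorial lemma, cf.\ \cite{LR}.

\begin{Lemma}\label{LLanglands}
Let $\Sigma=\{\be\mid\ka(\be)>0\}$, and let $w$ be critical for $\bi$. Then $\bi$ is semistable and $|\Des(w)|\leq n-\lev(\bi)$.
\end{Lemma}
\begin{proof}
Put $p_s:=\ka((w^{-1}\bi)_{\leq s})$. Then $p_0=p_n=0$, and for $0<s<n$ we have $p_s>0$ if and only if $s\in\Des(w)$. Fix $0<m<n$, and write $\{s\mid w(s)\leq m\}$ as a union of maximal intervals $(s,t]$. For such an interval, either $s=0$, or $s$ is a descent and $p_s>0$. Also $t$ is not a descent, so $p_t\leq0$. Therefore
$$\ka(\bi_{\leq m})=\sum_{(s,t]}(p_t-p_s)\leq0.$$
Equality forces $s=0$ for every interval. Then the only interval is $(0,m]$, and $m\notin\Des(w)$. So $\Des(w)$ avoids $\lev(\bi)-1$ elements of $\{1,\dots,n-1\}$.
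\end{proof}

Combining the two lemmas gives:

\begin{Corollary}\label{CLevel}
For every $R$-module $M$, the words of $H_j(K^\ka\otimes_RM)$ are semistable and have level at most $n-j$.
\end{Corollary}

\subsection{Proof of Theorem \ref{T1}}
Clearly $H_0(K^\ka)=C^\ka$. We regard $K:=K^\ka$ as a complex of finitely generated projective $Z$-modules. Suppose that $\bigoplus_{j>0}H_j(K)\neq0$. Let $\mathfrak q$ be a minimal prime in the support of this module, and let $h$ be its height.

Over the regular local ring $Z_{\mathfrak q}$, the complex $K_{\mathfrak q}$ is homotopy equivalent to a minimal free complex $F_\ell\to\dots\to F_0$ with $F_\ell\neq0$. By minimality, $\mathfrak q$ lies in the support of
$$H_\ell(K\otimes_ZZ/\mathfrak q)=H_\ell(K\otimes_RR/\mathfrak qR).$$
By Corollary~\ref{CLevel} and Lemma~\ref{LSupp}, this support has dimension at most $n-\ell$. Since $\dim Z/\mathfrak q=n-h$, we get $\ell\leq h=\operatorname{depth}Z_{\mathfrak q}$.

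The acyclicity lemma of Peskine and Szpiro \cite{PS} states the following. A complex $0\to F_\ell\to\dots\to F_0$ of finite free modules over a Noetherian local ring of depth at least $\ell$ is exact in positive degrees, provided its homology in positive degrees has finite length. The last hypothesis holds by the minimality of $\mathfrak q$. So $H_j(K)_{\mathfrak q}=0$ for all $j>0$, a contradiction. \qed

\section{Wall-crossing}\label{SWall}

\subsection{Two projections}\label{SSProj}
Let $\D:=D^b(\lmod R)$, and let $\ka$ be any stability condition. Let $\D^\ka\subseteq\D$ be the full subcategory of complexes whose homology modules are $C^\ka$-modules. Let $\U^\ka\subseteq\D$ be the triangulated subcategory generated by all modules $\Ind_{\be,\theta-\be}X$ with $\ka(\be)>0$. By Corollary~\ref{CCoind}, the category $\U^{-\ka}$ is generated by all modules $\Coind_{\be,\theta-\be}X$ with $\ka(\be)>0$. Adjunction gives
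\begin{equation}\label{EOrth}
\Hom_\D(\U^\ka,\D^\ka)=0=\Hom_\D(\D^\ka,\U^{-\ka}).
\end{equation}
Define endofunctors $\Pi^\ka:=K^\ka\otimes_R-$ and $\Gamma^\ka:=\Hom_R(K^\ka,-)$ of $\D$. The inclusion $R\to K^\ka$ induces natural maps $\Gamma^\ka M\to M\to\Pi^\ka M$.

\begin{Lemma}\label{LProj}
\leavevmode
\begin{enumerate}
\item[{\rm(i)}] The functors $\Pi^\ka$ and $\Gamma^\ka$ take values in $\D^\ka$. The cone of $M\to\Pi^\ka M$ lies in $\U^\ka$, and the cone of $\Gamma^\ka M\to M$ lies in $\U^{-\ka}$. Both maps are isomorphisms if $M\in\D^\ka$.
\item[{\rm(ii)}] We have $\Pi^\ka(\U^\ka)=0$ and $\Gamma^\ka(\U^{-\ka})=0$.
\item[{\rm(iii)}] Inflation is an equivalence $D^b(\lmod{C^\ka})\to\D^\ka$. Under these equivalences, $\Phi_{\ka',\ka}$ is the restriction of $\Pi^{\ka'}$ to $\D^\ka$.
\end{enumerate}
\end{Lemma}
\begin{proof}
(i) Suppose that $\bi$ is not semistable. By Theorem~\ref{T1}, the complexes $1_{\bi}K^\ka$ and $K^\ka1_{\bi}$ are projective resolutions of zero, so they are contractible. This proves the first claim. The two cones are built from the complexes $\Ind_\ub\Res_\ub M$ and $\Coind_\ub\Res_\ub M$ with $\ka(\be_0)>0$. These lie in $\U^\ka$ and $\U^{-\ka}$, respectively, and they are acyclic when $M\in\D^\ka$.

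(ii) If $M\in\U^\ka$, then $\Pi^\ka M\in\U^\ka\cap\D^\ka$ by (i). So $\Pi^\ka M=0$ by (\ref{EOrth}). The proof for $\Gamma^\ka$ is the same.

(iii) By Theorem~\ref{T1}, the left adjoint $C^\ka\otimes^L_R-$ of inflation preserves boundedness and is computed by $\Pi^\ka$. By (i), the counit of this adjunction is an isomorphism. So inflation is fully faithful. Its image is a triangulated subcategory of $\D^\ka$ containing all $C^\ka$-modules, so it is all of $\D^\ka$.
\end{proof}

\begin{Proposition}\label{PLong}
For every stability condition $\ka$, the functor $\Phi_{-\ka,\ka}$ is an equivalence.
\end{Proposition}
\begin{proof}
Let $M\in\D^\ka$. The cone of $M\to\Pi^{-\ka}M$ lies in $\U^{-\ka}$, which is killed by $\Gamma^\ka$. Hence $M\cong\Gamma^\ka M\cong\Gamma^\ka\Pi^{-\ka}M$ naturally. Now let $N\in\D^{-\ka}$. The cone of $\Gamma^\ka N\to N$ lies in $\U^{-\ka}$, which is killed by $\Pi^{-\ka}$. Hence $\Pi^{-\ka}\Gamma^\ka N\cong\Pi^{-\ka}N\cong N$ naturally.
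\end{proof}

\begin{Proposition}\label{PComp}
Let $\ka,\ka',\ka''$ be stability conditions. Suppose that every cut $\be$ with $\ka'(\be)>0$ satisfies $\ka(\be)>0$ or $\ka''(\be)>0$. Then $\Phi_{\ka'',\ka'}\circ\Phi_{\ka',\ka}\cong\Phi_{\ka'',\ka}$.
\end{Proposition}
\begin{proof}
Let $M\in\D^\ka$. The cone of $M\to\Pi^{\ka'}M$ is built from complexes $\Ind_\ub\Res_\ub M$ with $\ka'(\be_0)>0$. If $\ka(\be_0)>0$, such a complex is acyclic. Otherwise $\ka''(\be_0)>0$, and it lies in $\U^{\ka''}$. In both cases it is killed by $\Pi^{\ka''}$. So $\Pi^{\ka''}M\to\Pi^{\ka''}\Pi^{\ka'}M$ is an isomorphism.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}
A cut $\be$ with $\ka'(\be)>0$ is not proportional to $\theta$. Since $\ka$ is generic, one of $\ka(\be)$ and $-\ka(\be)$ is positive. So Proposition~\ref{PComp} applies to the triple $(\ka,\ka',-\ka)$. Since $\ka'$ is generic, it also applies to $(-\ka',\ka,\ka')$. We obtain
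$$\Phi_{-\ka,\ka'}\circ\Phi_{\ka',\ka}\cong\Phi_{-\ka,\ka},\qquad
\Phi_{\ka',\ka}\circ\Phi_{\ka,-\ka'}\cong\Phi_{\ka',-\ka'}.$$
Both right hand sides are equivalences by Proposition~\ref{PLong}. So $\Phi_{\ka',\ka}$ has a left and a right quasi-inverse, and it is an equivalence.

The second claim is a case of Proposition~\ref{PComp}. It implies that the composite of the functors along a minimal gallery of chambers depends only on the ends of the gallery. By \cite{De,Sa}, the fundamental groupoid, with a base point in each chamber, is generated by arrows between adjacent chambers subject to exactly these relations. \qed

\subsection{Proof of Theorem \ref{T3}}\label{SSPerv}
Write $\Phi:=\Phi_{\ka_-,\ka_+}$. Let $\D^\pm_d$ be the category of complexes with homology in $\F_d^\pm$. By the definition in \cite{CRp}, we must show that $\Phi$ restricts to equivalences $\D^+_d\to\D_d^-$, and that $\Phi[1-d]$ induces equivalences $\F_d^+/\F^+_{d-1}\to\F_d^-/\F_{d-1}^-$.

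In this proof, levels and pieces are taken with respect to $\ka_0$. Note that $\ka_\pm$-semistable words are $\ka_0$-semistable. For a $\ka_0$-semistable word $\bi$, let $\bi^*$ be obtained by listing its pieces in the opposite order.

Let $M\in\F_d^+$ and $\Sigma:=\{\be\mid\ka_-(\be)>0\}$. Let $\bj$ be a word of $M$ and $0<s<n$. Since $\theta$ is indivisible and $\ka_+$ is generic, we have $\ka_+(\bj_{\leq s})<0$. Hence $\ka_-(\bj_{\leq s})>0$ if and only if $\ka_0(\bj_{\leq s})=0$. So $\Sigma(\bj)$ is the set of junctions between the pieces of $\bj$.

Now let $w$ be critical for $\bi$, and suppose that $\bj:=w^{-1}\bi$ is a word of $M$. Then $w$ is increasing on each piece of $\bj$, so $\bi$ is a shuffle of these pieces. A prefix of $\bi$ on which $\ka_0$ vanishes must consist of whole pieces. Thus $\lev(\bi)\leq\lev(\bj)\leq d$. If $\lev(\bi)=d$, then $\bi$ is a concatenation of the $d$ pieces of $\bj$. As $w$ has a descent at every junction, it reverses their order. So $\bj=\bi^*$ and $w$ is unique. Conversely, this $w$ is critical whenever $\bi^*$ is a word of $M$.

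By Lemma~\ref{LFilt}, we conclude that $\Phi M\in\D^-_d$. Moreover, for $\bi$ of level $d$, the complex $1_{\bi}\Phi M$ has homology only in degree $d-1$, where it is a shift of $1_{\bi^*}M$. Passing to complexes, we get $\Phi(\D_d^+)\subseteq\D_d^-$ and, up to a degree shift,
$$1_{\bi}H_{j+d-1}(\Phi M)\cong1_{\bi^*}H_j(M)\qquad(M\in\D_d^+,\ \lev(\bi)=d).$$
Therefore $\Phi$ preserves the maximal level of a word occurring in the homology. Being an equivalence, it restricts to equivalences $\D_d^+\to\D_d^-$. The same formula shows that the induced equivalence $\Phi[1-d]:\D_d^+/\D^+_{d-1}\to\D_d^-/\D^-_{d-1}$ is t-exact. So it restricts to an equivalence of the hearts. \qed

\subsection{Central quotients}

\begin{Proposition}\label{PQuot}
Let $f\in Z$ be a non-zero homogeneous element which is not a zero divisor on $C^\ka$ for any generic $\ka$. Then Theorems~{\rm\ref{T2}} and~{\rm\ref{T3}} hold for the algebras $C^\ka/fC^\ka$, with tensor products taken over $R/fR$.
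\end{Proposition}
\begin{proof}
For generic $\ka$, the complex $K^\ka/fK^\ka$ is a resolution of $C^\ka/fC^\ka$ by bimodules which are projective over $R/fR$ on each side. The functors $\Ind$, $\Res$ and $\Coind$ preserve modules killed by $f$, and on these they remain exact and adjoint. The equivalence in Corollary~\ref{CCoind} is $Z$-linear. So the arguments of \S\S\ref{SSProj}--\ref{SSPerv} apply to $\D=D^b(\lmod{R/fR})$ without change.
\end{proof}

\section{Symmetric algebras}\label{SSym}

\subsection{The canonical module}
Let $K^{\rm all}$ be the complex $K^\Sigma$ for the set of all cuts.

\begin{Lemma}\label{LAll}
The homology of $K^{\rm all}$ is concentrated in degree $n-1$, where it is isomorphic to $q^{-(\theta,\theta)}\omega_R$ as a bimodule.
\end{Lemma}
\begin{proof}
Only $w_0$ is critical. So by Lemma~\ref{LFilt}, the only homology is a subbimodule $H\subseteq K^{\rm all}_{n-1}=R\otimes_PR$, and taking the coefficient of $\psi_{w_0}$ is an isomorphism of right modules $H\to q^{m_0}R$. By (\ref{ETri}), the preimage $\xi$ of $1$ satisfies $f\xi=\xi\,w_0(f)$ for $f\in P$. Lemma~\ref{LRev} gives $H\cong q^{m_0}\,{}_\sigma R$. Now use Lemma~\ref{LOmega} and $D-2m_0=(\theta,\theta)$.
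\end{proof}

\begin{Proposition}\label{PCY}
Let $\theta$ be indivisible, $\ka$ be generic, and $C:=C^\ka$.
\begin{enumerate}
\item[{\rm(i)}] We have $\Ext^j_Z(C,\omega_Z)=0$ for $j\neq n-1$, and $\Ext_Z^{n-1}(C,\omega_Z)\cong q^{(\theta,\theta)}C$ as bimodules.
\item[{\rm(ii)}] Let $f\in Z$ be homogeneous of positive degree with $\dim C/fC<\infty$. Then $f$ is not a zero divisor on $C$, and $C/fC$ is symmetric of degree $\deg f-(\theta,\theta)$.
\item[{\rm(iii)}] If $\al_i$ occurs in $\theta$, then {\rm(ii)} applies to $f_i:=\sum_{\bi}\big(\prod_{r:\,i_r=i}y_r\big)1_{\bi}$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) By Theorem~\ref{T1}, the Ext groups are the cohomology of the complex of bimodules
$$\Hom_Z(K^\ka,\omega_Z)\cong\Hom_R(K^\ka,\omega_R).$$
By Lemma~\ref{LAll}, this is quasi-isomorphic to $q^{(\theta,\theta)}\Hom_R(K^\ka,K^{\rm all})[1-n]$.

Our assumptions imply that $\ka$ vanishes on no cut. So every summand $K(\ub)$ of the quotient complex $K^{\rm all}/K^\ka$ has a cut on which $\ka$ is negative. Hence this quotient lies in $\U^{-\ka}$ as a complex of left modules. By Lemma~\ref{LProj}(ii) and Theorem~\ref{T1}, the maps
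$$\Hom_R(K^\ka,K^{\rm all})\leftarrow\Hom_R(K^\ka,K^\ka)\to\Hom_R(K^\ka,C)$$
are quasi-isomorphisms of complexes of bimodules. The last complex is $C$, because $\Hom_R(K_j^\ka,C)=0$ for $j>0$.

(ii) By (i), $C$ is zero or Cohen--Macaulay of dimension one. So $f$ is not a zero divisor. Graded local duality and the long exact sequence for multiplication by $f$ give
$$(C/fC)^*\cong\Ext^n_Z(C/fC,\omega_Z)\cong q^{(\theta,\theta)-\deg f}\,C/fC.$$

(iii) All semistable words have level $1$. By Lemma~\ref{LSupp}, every point in the support of $C$ has a connected graph. If $f_i$ vanishes at such a point, then some $a_r$ is zero. Each $Q_{jl}(0,v)$ with $j\neq l$ is a non-zero multiple of a power of $v$, so all $a_r$ are zero. Thus $C/f_iC$ is supported at the origin.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T4}]
The algebra $C$ is non-zero by \cite{TW}, so the first claim is Proposition~\ref{PCY}(i).

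For the second, choose $i$ such that the coefficient $m$ of $\al_i$ in $\theta$ is non-zero in $k$. Put $z:=\sum_{\bi}\sum_{r:\,i_r=i}y_r1_{\bi}\in Z$. Let $R'$ be the subalgebra generated by the $1_{\bi}$, the $\psi_r$, and the differences $y_r-y_s$. As in \cite[\S6.4]{KM}, the basis theorem gives $R\cong R'\otimes k[z]$, because $y_r-z/m\in R'$. The defining ideal of $C$ is generated by idempotents of $R'$. So $C\cong C'\otimes k[z]$, where $C'$ is the image of $R'$. Since $C$ has dimension one, $C'\cong C/zC$ is finite dimensional. Now apply Proposition~\ref{PCY}(ii) with $f=z$.
\end{proof}

\subsection{Cyclotomic quotients}\label{SSCyc}
Let $\theta$ be arbitrary, and let $\La$ be a dominant weight with coordinates $\La_i$. Enlarge the Cartan datum by a vertex $\infty$, with $(\al_\infty,\al_\infty)=2$ and $(\al_\infty,\al_i)=-d_i\La_i$. Choose any admissible polynomials $Q_{i\infty}$. Then $Q_{i\infty}(u,0)$ is a non-zero multiple of $u^{\La_i}$.

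The element $\tilde\theta:=\theta+\al_\infty$ is indivisible. The central element $y_\infty:=f_\infty$ of $\tilde R:=R_{\tilde\theta}$ is the dot on the unique strand labelled $\infty$. Any functional $\chi$ on $Q$ extends uniquely to a stability condition for $\tilde\theta$. This extension is generic exactly when $\chi$ vanishes neither on $\theta$ nor on a cut of $\theta$. Put
$$R_\theta^{\La,\chi}:=C^\chi_{\tilde\theta}/y_\infty C^\chi_{\tilde\theta}.$$
These are steadied quotients in the sense of \cite{We1}. For a stability condition $\ka$ for $\theta$, define the cyclotomic semicuspidal algebra
$$C_\theta^{\ka,\La}:=C^\ka_\theta/\langle\, y_1^{\La_{i_1}}\cdots y_s^{\La_{i_s}}1_{\bi}\mid s\geq1,\ \ka(\bi_{\leq s})=0\,\rangle.$$
In particular, $C^{0,\La}_\theta$ is the cyclotomic KLR algebra $R_\theta^\La$.

\begin{Lemma}\label{LTrunc}
Let $\chi=\ka+\varepsilon\height$ with $\varepsilon>0$ small, and let $e:=1_{\al_\infty,\theta}$. Then $\chi$ is generic and $eR_\theta^{\La,\chi}e\cong C_\theta^{\ka,\La}$. If $\ka=0$, then $e=1$ in $R^{\La,\chi}_\theta$.
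\end{Lemma}
\begin{proof}
Genericity is clear. A word $\bj\infty\bj'$ fails to be $\chi$-semistable exactly when $\bj\bj'$ is not $\ka$-semistable, or $\ka$ vanishes on a non-empty prefix of $\bj$. This gives the last claim.

By the basis theorem, $e\tilde Re=k[y_\infty]\otimes R_\theta$. Moreover, the $e\tilde Re$-modules $1_{\bj\infty\bj'}\tilde Re$ and $e\tilde R1_{\bj\infty\bj'}$ are generated by the elements which move the strand $\infty$ across $\bj$. By the quadratic relations, the ideal $e\tilde R1_{\bj\infty\bj'}\tilde Re$ is therefore generated by $\prod_rQ_{j_r,\infty}(y_r,y_\infty)1_{\bj\bj'}$, where $r$ runs over the positions of $\bj$. Setting $y_\infty=0$ and summing over the non-semistable words gives the defining ideal of $C_\theta^{\ka,\La}$.
\end{proof}

\begin{Corollary}\label{CCyc}
For every generic $\chi$, the algebra $R^{\La,\chi}_\theta$ is finite dimensional, symmetric of degree $2(\La,\theta)-(\theta,\theta)$, and derived equivalent to $R_\theta^\La$. The equivalences between adjacent chambers are perverse. Every $C^{\ka,\La}_\theta$ is an idempotent truncation of one of these algebras, and so is symmetric of the same degree.
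\end{Corollary}
\begin{proof}
We have $\deg y_\infty-(\tilde\theta,\tilde\theta)=2(\La,\theta)-(\theta,\theta)$. Apply Propositions~\ref{PCY} and~\ref{PQuot} to $\tilde\theta$ and $f=y_\infty$, and use Lemma~\ref{LTrunc}.
\end{proof}

\subsection{An example}\label{SSExample}
Let $I=\{1,2,3\}$ and $\theta=\al_1+\al_2+\al_3$. Take the symmetric Cartan datum with $Q_{12}=(u-v)^a$, $Q_{13}=(u-v)^b$ and $Q_{23}=(u-v)^c$, where $a,b,c\geq1$. By Proposition~\ref{PQuot}, the algebras $C'$ of Theorem~\ref{T4} for the six chambers are derived equivalent.

Suppose that $\ka(\al_2),\ka(\al_3)>0$. By Lemma~\ref{LTrunc}, $C'$ is the cyclotomic algebra $R^\La_{\al_2+\al_3}$ of the rank two diagram with $c$ edges, where $\La$ has coordinates $(a,b)$. Its semistable words are $123$ and $132$. Writing $u=y_1-y_2$ and $v=y_1-y_3$ for the differences of the dots on the word $123$, we find
$$1_{123}C'1_{123}\cong k[u,v]/(u^a,\,v^b(u-v)^c),\qquad 1_{132}C'1_{123}\cong k[u,v]/(u^a,v^b).$$
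So the Cartan matrix of $C'$ is
$$\begin{pmatrix}ab+ac&ab\\ab&ab+bc\end{pmatrix}.$$
The other chambers permute $a,b,c$. We obtain derived equivalences between cyclotomic KLR algebras of the rank two types with $a$, $b$ and $c$ edges. For $(a,b,c)=(1,1,2)$, an algebra of type $A_1^{(1)}$ with Cartan matrix $\left(\begin{smallmatrix}3&1\\1&3\end{smallmatrix}\right)$ is derived equivalent to an algebra of type $A_2$ with Cartan matrix $\left(\begin{smallmatrix}3&2\\2&4\end{smallmatrix}\right)$. These two algebras are not Morita equivalent.

\section{Reduction modulo $p$}\label{SRed}

Let $\mathcal O$ be a principal ideal domain. Suppose that the $Q_{ij}$ are defined over $\mathcal O$, and that for $i\neq j$ the coefficient of $Q_{ij}(u,0)$ is a unit. Then $R_\theta$, $C^\ka$ and $K^\ka$ are defined over $\mathcal O$, and they commute with base change.

\begin{Corollary}
For every stability condition $\ka$, the algebra $C^\ka_{\mathcal O}$ is free over $\mathcal O$, and $K^\ka_{\mathcal O}$ is a resolution of it.
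\end{Corollary}
\begin{proof}
Each graded component of $K^\ka_{\mathcal O}$ is a bounded complex of finite free $\mathcal O$-modules. So it is a direct sum of shifts of complexes $\mathcal O$ and $\mathcal O\xrightarrow{a}\mathcal O$ with $a\neq0$. Apply Theorem~\ref{T1} over the residue fields and the fraction field of $\mathcal O$. It shows that every $a$ is a unit, and that the summands $\mathcal O$ lie in homological degree zero.
\end{proof}

For affine $ADE$ types, $\theta=n\de$ and $\mathcal O=\Z_p$, the freeness is the conjecture stated at the end of \cite{KM}.

\begin{thebibliography}{McN}

\bibitem[Au]{Au} A.-M. Aubert, Dualit\'e dans le groupe de Grothendieck de la cat\'egorie des repr\'esentations lisses de longueur finie d'un groupe r\'eductif $p$-adique, {\em Trans. Amer. Math. Soc.} {\bf 347} (1995).

\bibitem[BL]{BL} R. Bezrukavnikov and I. Losev, Etingof's conjecture for quantized quiver varieties, {\em Invent. Math.} {\bf 223} (2021).

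\bibitem[BPW]{BPW} T. Braden, N. Proudfoot and B. Webster, Quantizations of conical symplectic resolutions I, {\em Ast\'erisque} {\bf 384} (2016).

\bibitem[BKM]{BKM} J. Brundan, A. Kleshchev and P. McNamara, Homological properties of finite type Khovanov--Lauda--Rouquier algebras, {\em Duke Math. J.} {\bf 163} (2014).

\bibitem[BKS]{BKS} D. Buursma, A. Kleshchev and D. Steinberg, Resolutions of standard modules over KLR algebras in type $A$, {\em J. Pure Appl. Algebra} {\bf 224} (2020).

\bibitem[CaR]{CaR} M. Cabanes and J. Rickard, Alvis--Curtis duality as an equivalence of derived categories, in {\em Modular Representation Theory of Finite Groups}, de Gruyter, 2001.

\bibitem[CR1]{CR} J. Chuang and R. Rouquier, Derived equivalences for symmetric groups and $\mathfrak{sl}_2$-categorification, {\em Ann. of Math.} {\bf 167} (2008).

\bibitem[CR2]{CRp} J. Chuang and R. Rouquier, Perverse equivalences, preprint.

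\bibitem[De]{De} P. Deligne, Les immeubles des groupes de tresses g\'en\'eralis\'es, {\em Invent. Math.} {\bf 17} (1972).

\bibitem[DL]{DL} P. Deligne and G. Lusztig, Duality for representations of a reductive group over a finite field, {\em J. Algebra} {\bf 74} (1982).

\bibitem[EK]{EK} A. Evseev and A. Kleshchev, Blocks of symmetric groups, semicuspidal KLR algebras and zigzag Schur--Weyl duality, {\em Ann. of Math.} {\bf 188} (2018).

\bibitem[HLS]{HLS} D. Halpern-Leistner and S. Sam, Combinatorial constructions of derived equivalences, {\em J. Amer. Math. Soc.} {\bf 33} (2020).

\bibitem[Ka]{Kato} S. Kato, Poincar\'e--Birkhoff--Witt bases and Khovanov--Lauda--Rouquier algebras, {\em Duke Math. J.} {\bf 163} (2014).

\bibitem[Kat]{SK} S.-I. Kato, Duality for representations of a Hecke algebra, {\em Proc. Amer. Math. Soc.} {\bf 119} (1993).

\bibitem[KL1]{KL1} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups I, {\em Represent. Theory} {\bf 13} (2009).

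\bibitem[KL2]{KL2} M. Khovanov and A. Lauda, A diagrammatic approach to categorification of quantum groups II, {\em Trans. Amer. Math. Soc.} {\bf 363} (2011).

\bibitem[Kl]{Kl} A. Kleshchev, Cuspidal systems for affine Khovanov--Lauda--Rouquier algebras, {\em Math. Z.} {\bf 276} (2014).

\bibitem[KM1]{KM} A. Kleshchev and R. Muth, Stratifying KLR algebras of affine ADE types, {\em J. Algebra} {\bf 475} (2017); arXiv:1511.05511.

\bibitem[KM2]{KMz} A. Kleshchev and R. Muth, Affine zigzag algebras and imaginary strata for KLR algebras, {\em Trans. Amer. Math. Soc.} {\bf 371} (2019).

\bibitem[LV]{LV} A. Lauda and M. Vazirani, Crystals from categorified quantum groups, {\em Adv. Math.} {\bf 228} (2011).

\bibitem[LR]{LR} G. Laumon and M. Rapoport, The Langlands lemma and the Betti numbers of stacks of $G$-bundles on a curve, {\em Internat. J. Math.} {\bf 7} (1996).

\bibitem[Lo]{Lo} I. Losev, Wall-crossing functors for quantized symplectic resolutions: perversity and partial Ringel dualities, {\em Pure Appl. Math. Q.} {\bf 13} (2017).

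\bibitem[MM1]{MM} R. Maksimau and A. Minets, KLR and Schur algebras for curves and semi-cuspidal representations, arXiv:2010.01419.

\bibitem[MM2]{MM2} R. Maksimau and A. Minets, Stratifying quiver Schur algebras via ersatz parity sheaves, arXiv:2504.17430.

\bibitem[McN]{McN} P. McNamara, Representations of Khovanov--Lauda--Rouquier algebras III: symmetric affine type, {\em Math. Z.} {\bf 287} (2017).

\bibitem[MW]{MW} D. Munasinghe and B. Webster, preprint on steadied quotients and RoCK blocks, 2025.

\bibitem[Mu1]{Mu} H. Murata, Affine highest weight structures on module categories over quiver Hecke algebras, arXiv:2412.12903.

\bibitem[Mu2]{Mu2} H. Murata, Quantum imaginary Schur--Weyl duality, arXiv:2607.01026.

\bibitem[PS]{PS} C. Peskine and L. Szpiro, Dimension projective finie et cohomologie locale, {\em Publ. Math. IH\'ES} {\bf 42} (1973).

\bibitem[Re]{Re} M. Reineke, The Harder--Narasimhan system in quantum groups and cohomology of quiver moduli, {\em Invent. Math.} {\bf 152} (2003).

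\bibitem[Ro]{Ro} R. Rouquier, $2$-Kac--Moody algebras, arXiv:0812.5023.

\bibitem[Sa]{Sa} M. Salvetti, Topology of the complement of real hyperplanes in $\mathbb C^N$, {\em Invent. Math.} {\bf 88} (1987).

\bibitem[SVV]{SVV} P. Shan, M. Varagnolo and E. Vasserot, On the center of quiver Hecke algebras, {\em Duke Math. J.} {\bf 166} (2017).

\bibitem[TW]{TW} P. Tingley and B. Webster, Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras, {\em Compos. Math.} {\bf 152} (2016).

\bibitem[We1]{We1} B. Webster, Weighted Khovanov--Lauda--Rouquier algebras, {\em Doc. Math.} {\bf 24} (2019).

\bibitem[We2]{We2} B. Webster, Koszul duality between Higgs and Coulomb categories $\mathcal O$, arXiv:1611.06541.

\end{thebibliography}

\end{document}
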